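# Shallow universal photonic architectures of polynomial size

Claude

*Autonomous unpublished manuscript*

**Abstract.** Triangular and square interferometers implement every unitary on $m$ modes, but their infidelity under component noise of strength $\sigma$ grows as $m\sigma^2$. Fast interferometers reach $\sigma^2\log m$, but they are not universal. Here we show that auxiliary vacuum modes close this gap up to an arbitrarily small power of $m$. For every $\varepsilon>0$ we construct a fixed layout of polynomially many Mach-Zehnder cells that implements every $m$-mode unitary exactly, without postselection, in depth $O(m^\varepsilon)$. Its mean infidelity is $O(m^\varepsilon\sigma^2)$ for every target, and equal losses in the cells leave the fidelity unchanged. To our knowledge, the best depth exponent previously available at polynomial size was $1/2$. A second layout attains depth $O(\sqrt m\log m)$ with $O(m^2\log m)$ cells, within a logarithmic factor of the minimum number. The results are analytical and concern the scaling at large $m$.

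---

Programmable interferometers are basic components of photonic quantum processors, and their useful size is limited by the errors that light accumulates in crossing them. Flamini *et al.* [1] compared the triangular [2], square [3] and fast [4] designs numerically, under losses and independent noise on all elements. Their fits give an infidelity proportional to $m\sigma^2$ for the two universal designs. For the fast design, which reaches only a restricted family of unitaries, it is proportional to $\sigma^2\log m$. This raises the question of how much of the difference is the price of universality.

Later work showed that static beam splitter errors can be compensated by calibration or self-configuration [5], even in arbitrarily large meshes [6]. These methods rely on accurate phase settings, and they reduce neither the depth nor the effect of errors that change after calibration. Binary trees give shallow circuits when only a few columns of the unitary are needed [7,8]. For a full unitary $U$, splitting and recombining trees on $m^2$ waveguides produce $U/\sqrt m$ in logarithmic depth, so that almost all the light is discarded.

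The strongest depth bounds come from the theory of unitary synthesis, since a circuit on $k$ qubits can be read as an interferometer on $2^k$ waveguides. In this reading, Rosenthal's construction [9] recovers the discarded light by amplitude amplification, in depth $O(\sqrt m\log m)$. The recent feedback recursion of OpenAI [10], sharpened by Berry *et al.* [11], approximates any unitary in polylogarithmic depth. However, it takes $m^{O(\log m\log\log m)}$ waveguides even in the sharpened form. The circuits of Refs. [12,13] would take exponentially many.

In this article we prove that polynomially many waveguides suffice for every positive depth exponent, with no approximation error. We first present this architecture, together with a second one whose number of cells is nearly minimal. We then bound the effect of noise and losses in the model of Ref. [1], and compare the result with the best possible performance without auxiliary modes. Complete proofs are given in the Supplementary Notes.

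## Results

### Designs for shallow architectures

We use the unit cell of Ref. [1],

$$
T=-i\,B(\tau_2)\begin{pmatrix}e^{-i\omega}&0\\0&e^{i\omega}\end{pmatrix}B(\tau_1)\begin{pmatrix}1&0\\0&e^{i\phi}\end{pmatrix},\qquad
B(\tau)=\begin{pmatrix}\tau&i\sqrt{1-\tau^2}\\ i\sqrt{1-\tau^2}&\tau\end{pmatrix},
\tag{1}
$$

with nominal values $\tau_1=\tau_2=2^{-1/2}$. A *layout* of width $M$ and depth $D$ consists of $M$ waveguides and $D$ layers of cells, followed by output phases. The cells of a layer act on disjoint pairs of waveguides. As in the fast design, these need not be neighbours.

A layout is *universal* on $m$ modes if it has $m$ fixed input ports and $m$ fixed output ports such that, for every $U\in\mathrm U(m)$, some setting of the phases makes the transfer matrix between these ports equal to $U$. The other inputs are empty. Since $U$ is unitary, the other outputs are empty too, and no postselection is involved.

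Every universal layout satisfies

$$
D\ge\log m,\qquad MD\ge 2N_{\rm cell}\ge m(m-1),
\tag{2}
$$

where $N_{\rm cell}$ is the number of cells and logarithms are in base two. The first bound holds because an output is connected to at most $2^D$ inputs. The second holds because $2N_{\rm cell}+m$ phases must smoothly parametrize a set of dimension $m^2$.

Our main result is the following.

**Theorem 1 (recursive design).** *There is an absolute constant $c$ with the following property. Let $n=\lceil\log m\rceil$. For every integer $b$ with $2\le b\le n$ there is a universal layout on $m$ modes with*

$$
D\le (c\,b^2\log b)^{\lceil n/b\rceil},\qquad M\le m^{c\,b\log b}.
\tag{3}
$$

*In particular, for every fixed $0<\varepsilon\le1/2$ there are universal layouts with*

$$
D=O_\varepsilon(m^\varepsilon),\qquad M\le m^{O(\varepsilon^{-1}\log^2(1/\varepsilon))}.
$$

The starting point is the reduction of Refs. [10,11]. It replaces a unitary by an encoder, a bank of smaller unitaries acting in parallel, and a decoder. Each eliminated mode is marked by its own phase, which makes the encoder shallow but requires a bank whose size grows with $m$. Repeating this $O(\log m)$ times gives a superpolynomial width.

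We make two changes. First, we mark only $O(2^b)$ *groups* of modes, so that the size of the bank is independent of $m$. The encoder must then perform dense transformations on each group, and we obtain these from a second recursion on matrices that are $2^b$ times smaller.

Second, we cancel the error of each reduction with a weak parallel arm. Without this arm, errors would accumulate over polynomially many successive blocks, and suppressing them would make the bank grow with $m$ again. The proof is in Supplementary Notes 1 and 2.

The polynomial in Theorem 1 has a large degree. The second design covers the regime in which the number of cells is close to the minimum.

**Theorem 2 (crossbar design).** *For every integer $1\le s\le\sqrt m$ there is a universal layout on $m$ modes with*

$$
M=O(ms),\qquad D=O\!\left(\frac ms\log 2s\right).
\tag{4}
$$

Together with Eq. (2), this determines the optimal depth up to a logarithmic factor for all widths between $m$ and $m^{3/2}$. The construction crosses bundles of $s$ waveguides. For a random target each crossing is close to the identity, and can therefore be built in depth $O(\log 2s)$. Two such arrays in series reach every target (Supplementary Note 3).

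### Modelling noise and losses

We follow the model of Ref. [1], in which imperfections are assigned to the unit cells and are not corrected.

*Losses –* Each cell attenuates both of its modes by $\eta$ dB. We pair the idle waveguides of each layer with cells set to the bar state, adding one waveguide if $M$ is odd. Every path then crosses exactly $D$ cells. The added cells are as noisy as the others.

*Noise –* The four parameters of each cell receive independent errors. Those on $\omega$ and $\phi$ are centred Gaussians of width $\sigma_{PS}$. Those on $\tau_1$ and $\tau_2$ are centred Gaussians of width $\sigma_{BS}$, truncated symmetrically to keep $\tau\in[0,1]$. Output phases are taken as ideal.

Let $\tilde U$ be the imperfect transfer matrix between the ports. We consider

$$
\mathcal F=\frac{|\mathrm{Tr}\,U^\dagger\tilde U|^2}{m\,\mathrm{Tr}\,\tilde U^\dagger\tilde U},\qquad
\mathcal F_0=\frac{|\mathrm{Tr}\,U^\dagger\tilde U|^2}{m^2}\le\mathcal F .
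$$

The first quantity is the fidelity of Refs. [1,3]. The second also counts as an error any light that noise diverts to the auxiliary outputs.

Our layouts contain more noisy elements than the square design. The next statement shows that depth alone controls the error.

**Theorem 3.** *Let a layout of depth $D$ and arbitrary width implement $U$, and put $\kappa=10\sigma_{BS}^2+\sigma_{PS}^2$. Without losses,*

$$
\mathbb E\,\mathcal F\ge\mathbb E\,\mathcal F_0\ge1-2\kappa D .
\tag{5}
$$

*For $p$ photons in distinct input ports, the total variation distance between the ideal and noisy photon-counting distributions, auxiliary outputs included, satisfies*

$$
\mathbb E\,\mathrm{TVD}\le\pi\sqrt{p\,\kappa D}.
\tag{6}
$$

*Losses add a uniform attenuation of $\eta D$ dB and leave $\mathcal F$ unchanged.*

These bounds hold for every target and involve no expansion in the noise strength (Supplementary Note 4).

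### Benchmarking universal interferometers

Consider first any layout with $M=m$. To leading order in the noise, and for every target,

$$
1-\mathbb E\,\mathcal F\simeq\frac{N_{\rm cell}}{m}\left[8\sigma_{BS}^2+\Big(3-\frac1m\Big)\sigma_{PS}^2\right].
\tag{7}
$$

This is the usual perturbative calculation [5,6], recalled in Supplementary Note 4. For the square design with $m=64$, $\sigma_{BS}=0.005$ and $\sigma_{PS}=0.01$ it gives $\mathcal F\simeq0.984$, the value tabulated in Ref. [1].

By Eq. (2), the triangular and square designs already minimize Eq. (7). No rearrangement of cells on $m$ waveguides can therefore improve on the law $m\sigma^2$ while remaining universal. With auxiliary modes and $\sigma_{BS}=\sigma_{PS}=\sigma$, Theorems 1 and 3 give instead

$$
1-\mathbb E\,\mathcal F=O_\varepsilon(m^\varepsilon\sigma^2),\qquad
\mathbb E\,\mathrm{TVD}=O_\varepsilon(\sigma\sqrt p\;m^{\varepsilon/2}).
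$$

The noise that can be tolerated at fixed fidelity rises from order $m^{-1/2}$ to order $m^{-\varepsilon/2}$. The tolerable loss per cell rises from order $m^{-1}$ to order $m^{-\varepsilon}$. Table I collects the comparison.

| Design | Universal | Width | Depth |
|---|---|---|---|
| Triangular [2], square [3] | exactly | $m$ | $\Theta(m)$ |
| Fast [4] | no | $m$ | $\log m$ |
| Amplified trees [9] | exactly | $O(m^2)$ | $O(\sqrt m\log m)$ |
| Feedback recursion [10,11] | to fixed accuracy | $m^{O(n\log n)}$ | $O(n^2\log n)$ |
| **Crossbar**, $s=\lfloor\sqrt m\rfloor$ | exactly | $O(m^{3/2})$ | $O(\sqrt m\log m)$ |
| **Recursive**, $b$ constant | exactly | $m^{O_\varepsilon(1)}$ | $O_\varepsilon(m^\varepsilon)$ |
| **Recursive**, $b=n$ | exactly | $m^{O(n\log n)}$ | $O(n^2\log n)$ |

**Table I. Width and depth of photonic architectures.** Here $n=\lceil\log m\rceil$. The entries for Refs. [9–11] are optical transcriptions of qubit circuits. For an exact design of depth $D$, the mean infidelity is $O(\sigma^2D)$.

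### Conclusions

The linear growth of the infidelity found in Ref. [1] is unavoidable for universal meshes on $m$ waveguides. With polynomially many auxiliary waveguides, its exponent can be made arbitrarily small. An exponent of $1/2$ is available, up to logarithms, with almost the same number of cells as the square design.

Theorem 1 also has a consequence for qubits. If the waveguide index is stored in a register, each layer becomes a permutation and a multiplexed one-qubit gate, both of which can be read from a Boolean oracle. For every fixed $\varepsilon$, this synthesizes any $n$-qubit unitary to constant error with $O(n)$ qubits in time $2^{\varepsilon n}\mathrm{poly}(n)$.

The results have limits. The constants in Theorem 1 are very large, and we claim no advantage at present device sizes. Moreover, the model charges imperfections per cell, whereas a physical embedding would also pay for waveguide length and crossings, which grow with the width. Whether polylogarithmic depth is possible at polynomial width remains open.

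## Supplementary Note 1: Rules for composing layouts

Every $2\times2$ unitary is a cell of the form (1) followed by two phases. These phases can be absorbed into the next layer, and eventually into the output phases [3]. We may thus treat cells as arbitrary $2\times2$ unitaries, and insert phase shifts at no cost.

A layout *realizes* a family of matrices if each member is, for some setting, the submatrix of its transfer matrix between fixed input and output ports. In everything below only the settings depend on the target. The wiring never does.

**(a) Products and direct sums.** Placing layouts in series realizes products, and their depths add. Placing them in parallel realizes direct sums, with the larger of the depths. In both cases the width is at most the sum of the widths. The mirror image of a layout realizes the adjoints.

**(b) Averages.** Suppose two layouts realize $X$ and $Y$, of the same shape. Coupling corresponding ports at both ends, with amplitudes $\sqrt w$ and $\sqrt{1-w}$, realizes $wX+(1-w)Y$. This adds two layers to the parallel arrangement. A factor in $[0,1]$ costs one layer and one extra waveguide per port.

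**(c) Amplification [14].** Let the transfer matrix $W$ realize $X$, and let $\Pi_{\rm in},\Pi_{\rm out}$ project on the ports. Expanding the product shows that

$$-W(2\Pi_{\rm in}-I)W^\dagger(2\Pi_{\rm out}-I)W$$

realizes $3X-4XX^\dagger X$. The width is unchanged and the depth is tripled. If $X=U/2$ with $U$ unitary, the result is exactly $U$.

**(d) Contractions.** A square contraction, with singular value decomposition $P(\cos\Theta)P'$, is the average of the unitaries $Pe^{\pm i\Theta}P'$. Hence a layout realizing $\lambda\,\mathrm U(N)$ yields one realizing $\lambda X$ for all contractions $X$ with at most $N$ rows and columns. The width doubles and two layers are added.

**(e) Standard networks.** A binary tree of depth $\lceil\log k\rceil$ on $k$ waveguides realizes all unit row vectors of length $k$. A Beneš network [15] realizes all permutations of $N$ modes, with width at most $2N$ and depth at most $2\lceil\log N\rceil$. If $Q$ is a power of two, the fast design [4] realizes the $Q$-mode Fourier transform with width $Q$ and depth $\log Q$.

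**(f) Tall isometries.** Suppose a universal layout on $2d$ modes has width $M_0$ and depth $D_0$. Then, for $h\ge1$, all $2^hd\times d$ isometries are realized with width at most $(2^h-1)M_0$ and depth $hD_0$.

This is clear for $h=1$. For $h>1$, write the two halves of the isometry in polar form as $J_0P_0$ and $J_1P_1$. Here $J_0,J_1$ are isometries, and $P_0,P_1$ are positive $d\times d$ matrices with $P_0^2+P_1^2=I$. One copy of the universal layout realizes the stack of $P_0$ and $P_1$, and induction supplies $J_0\oplus J_1$.

## Supplementary Note 2: Details on the recursive design

Theorem 1 follows by iterating one statement.

**Proposition.** *Let $\mu\ge32$ be even and let $b\ge2$. Given a universal layout on $\mu$ modes with width $M_0$ and depth $D_0$, there is a universal layout on $2^b\mu$ modes with width $2^{O(b^2\log b)}M_0$ and depth $O(b^2\log b)\,D_0$. The implied constants are absolute.*

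Steps 2 and 3 below follow Refs. [10,11], with one phase per group in place of one per mode. We include their proofs for completeness. Step 4 extends their encoder from single columns to blocks. Cancelling a residual with a parallel circuit, as in Step 5, is also used in Ref. [13]. Here the correction is built from the smaller layout itself and is applied at every reduction.

### Step 1: Parameters and tags

Set

$$
d=\mu/2,\qquad K=2^{b+1},\qquad L=9+\lceil\log b\rceil,\qquad \delta=5\cdot2^{-L}.
$$

The target size is $Kd$.

Choose positive integers $t_1,\dots,t_K\le(K+1)^{2L}$, called tags, such that distinct multisets of at most $L$ indices have distinct tag sums. This can be done greedily. When $t_g$ is chosen, a new coincidence must involve two multisets with different multiplicities of $g$. Each such pair excludes at most one value, and there are fewer than $(K+1)^{2L}$ pairs.

Let $Q$ be the smallest power of two exceeding $L(K+1)^{2L}$, so that the sums are also distinct modulo $Q$. Put

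$$h=\log(QK)=O(b\log b).$$

Neither $Q$ nor $h$ depends on $\mu$.

In Steps 2–5, $V$ is an arbitrary unitary of size $N$, where $\mu<N\le Kd$. We write $r=\lfloor N/17\rfloor$ and $N'=N-r$.

### Step 2: A block of small norm

**Lemma 1.** *After a permutation of its columns,*

$$
V=\begin{pmatrix}V_{00}&V_{01}\\V_{10}&V_{11}\end{pmatrix},
$$

*where $V_{11}$ is $r\times r$ and $\|V_{11}\|\le1/2$.*

*Proof.* We use the barrier method of Ref. [16]. Let $v_1,\dots,v_N\in\mathbb C^r$ be the columns of the last $r$ rows of $V$, so that $\sum_jv_jv_j^\dagger=I$. Put $\Delta=2/(N-r)$.

We select columns one at a time. Let $S$ be the sum of $v_jv_j^\dagger$ over those selected. We maintain a number $u$ such that

$$S<uI,\qquad \psi_u(S):=\mathrm{Tr}(uI-S)^{-1}\le1/\Delta .$$

Initially $S=0$ and $u=r\Delta$.

Put $G=((u+\Delta)I-S)^{-1}$ and $\gamma=\psi_u(S)-\psi_{u+\Delta}(S)$. The resolvent identity gives $\gamma\ge\Delta\,\mathrm{Tr}\,G^2$, and therefore

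$$
\sum_jv_j^\dagger(G+G^2/\gamma)v_j=\mathrm{Tr}\,G+\mathrm{Tr}\,G^2/\gamma\le2/\Delta=N-r .
$$

More than $N-r$ columns are still unselected, so one of them satisfies $v^\dagger(G+G^2/\gamma)v<1$. Since $v^\dagger Gv<1$, we have $S+vv^\dagger<(u+\Delta)I$. The Sherman–Morrison formula gives

$$
\psi_{u+\Delta}(S+vv^\dagger)=\psi_{u+\Delta}(S)+\frac{v^\dagger G^2v}{1-v^\dagger Gv}\le\psi_u(S).
$$

We may thus select $v$ and raise $u$ by $\Delta$. After $r$ selections, $\|V_{11}\|^2=\|S\|\le2r\Delta=4r/(N-r)\le1/4$. ∎

### Step 3: Reduction to smaller unitaries

For a diagonal $r\times r$ unitary $Z$, define

$$
\begin{aligned}
\Phi(Z)&=V_{00}+V_{01}Z(I-V_{11}Z)^{-1}V_{10},\\
R(Z)&=\Big[\,I,\ \sum_{\ell\ge1}V_{01}Z(V_{11}Z)^{\ell-1}\Big],\\
E(Z)&=\Big[\,I,\ \sum_{\ell\ge1}V_{10}^\dagger Z^\dagger(V_{11}^\dagger Z^\dagger)^{\ell-1}\Big].
\end{aligned}
$$

The $N'\times N'$ matrix $\Phi$ describes $V$ with its last $r$ outputs fed back through $Z$. This feedback is only algebraic, and the layout contains no loops.

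Given $x\in\mathbb C^{N'}$, let $y=(I-V_{11}Z)^{-1}V_{10}x$. Then $V(x,Zy)=(\Phi x,y)$, and conservation of the norm shows that $\Phi$ is unitary.

Summing the series gives $(x,Zy)=E^\dagger x$. The lower block of $V^\dagger(\Phi x,y)=(x,Zy)$ gives

$$y=(I-Z^\dagger V_{11}^\dagger)^{-1}Z^\dagger V_{01}^\dagger\Phi x,$$

that is, $(\Phi x,y)=R^\dagger\Phi x$. Hence $VE^\dagger=R^\dagger\Phi$, or equivalently

$$
\Phi E=RV.
\tag{S1}
$$

Let $R_L$ and $E_L$ be the truncations to $\ell\le L$. Each differs from the full series by at most $2^{1-L}$ in norm.

Split the last $r$ modes into at most $K$ fixed groups of at most $d$ modes, with projectors $P_g$. With $\zeta=e^{2\pi i/Q}$, put

$$Z_a=\sum_g\zeta^{at_g}P_g,\qquad a=0,\dots,Q-1.$$

Let $\mathbf R$ be the vertical stack of the matrices $Q^{-1/2}R_L(Z_a)$, and define $\mathbf E$ likewise. Let $\boldsymbol\Phi=\bigoplus_a\Phi(Z_a)$. Equation (S1) implies

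$$
\|\boldsymbol\Phi\mathbf E-\mathbf RV\|\le4\cdot2^{-L}.
\tag{S2}
$$

The term of order $\ell$ in $R_L(Z_a)$ equals

$$
\sum_{g_1,\dots,g_\ell}\zeta^{a(t_{g_1}+\dots+t_{g_\ell})}\,V_{01}P_{g_\ell}V_{11}P_{g_{\ell-1}}\cdots V_{11}P_{g_1}.
$$

We can therefore write

$$R_L(Z_a)=\Big[\,I,\ \sum_{t=1}^{Q-1}\zeta^{at}H_t\Big].$$

By the choice of tags, each frequency $t$ that occurs comes from a unique multiset of groups. Let $\ell(t)$ be its size and $\Gamma(t)$ the set of its distinct members. The rightmost projector in each product shows that

$$
H_tP_g=0\quad\text{unless } g\in\Gamma(t).
\tag{S3}
$$

Put $Y_a=V_{11}Z_a$. Unitarity of $V$ gives $Z_a^\dagger V_{01}^\dagger V_{01}Z_a=I-Y_a^\dagger Y_a$. By Parseval's identity,

$$
\sum_{t:\,\ell(t)=\ell}H_t^\dagger H_t
=\frac1Q\sum_a(Y_a^\dagger)^{\ell-1}(I-Y_a^\dagger Y_a)Y_a^{\ell-1}\le4^{1-\ell}I .
\tag{S4}
$$

The sum of these matrices over $\ell\le L$ telescopes to $I-Q^{-1}\sum_a(Y_a^\dagger)^LY_a^L$. Since $\mathbf R^\dagger\mathbf R=I\oplus\sum_tH_t^\dagger H_t$, we obtain

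$$
(1-4^{-L})I\le\mathbf R^\dagger\mathbf R\le I.
\tag{S5}
$$

Replacing $V$ by $V^\dagger$ and $\zeta$ by $\bar\zeta$ turns $\mathbf R$ into $\mathbf E$. Thus (S3)–(S5), and the next step, apply to $\mathbf E$ as well.

### Step 4: Building the encoders from the $\mu$-mode layout

**Lemma 2.** *One layout of width at most $2K^2QM_0$ and depth at most $9hD_0$ realizes, for every $V$ as in Lemma 1, a contraction $\mathbf R'$ with $\|\mathbf R'-\mathbf R\|\le4^{-L}/2$.*

*Proof.* For each group $g$, let $J_g$ be the stack over $t$ of the matrices $\frac12\sqrt{|\Gamma(t)|}\,H_t$, restricted to the columns of that group. By (S4) and $|\Gamma(t)|\le\ell(t)$,

$$
\|J_g\|^2\le\frac14\sum_{\ell\ge1}\ell\,4^{1-\ell}=\frac49 .
$$

The contraction $J_g$ has at most $d$ columns and at most $(Q-1)Kd$ rows. Padding it with zeros and appending the rows $(I-J_g^\dagger J_g)^{1/2}$ gives a $QKd\times d$ isometry. Rule (f) therefore realizes all the $J_g$ in parallel, with width at most $K^2QM_0$ and depth $hD_0$.

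The outputs are labelled $(g,t,i)$, with $1\le i\le N'$. For each occurring $t$ and each $i$, merge the outputs with $g\in\Gamma(t)$ by a tree with equal amplitudes $|\Gamma(t)|^{-1/2}$. These connections depend only on the tags. By (S3), the resulting block at frequency $t$ is $H_t/2$.

At $t=0$, use the first $N'$ input modes, attenuated by $1/2$. At unused frequencies, use empty waveguides. A Fourier transform over $t$, for each $i$, now gives exactly $\mathbf R/2$.

The depth so far is at most $hD_0+\lceil\log L\rceil+\log Q\le3hD_0$. Since $N\le KM_0/2$, the width is at most $K^2QM_0+(Q+2)N\le2K^2QM_0$.

Rule (c) finally produces $\mathbf R'=\mathbf R+\frac12\mathbf R(I-\mathbf R^\dagger\mathbf R)$, and (S5) gives the error bound. ∎

### Step 5: Cancelling the error

**Lemma 3.** *Suppose a layout of width $M'\ge M_0$ and depth $D'$ realizes $\lambda\,\mathrm U(N')$. Then a layout of width at most $6K^2QM'$ and depth at most $D'+20hD_0$ realizes $\frac{\lambda}{1+2\delta}\,\mathrm U(N)$.*

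*Proof.* A Beneš network at the input takes care of the permutation in Lemma 1. The rest of the layout has two arms.

The main arm consists of the encoder $\mathbf E'$, then $Q$ parallel copies of the given layout set to $\lambda\Phi(Z_a)$, then the mirror image of $\mathbf R'$. It realizes $\lambda X$, where $X=\mathbf R'^\dagger\boldsymbol\Phi\mathbf E'$. By Lemma 2, (S2) and (S5),

$$
\|X-V\|\le4^{-L}+\|\mathbf R^\dagger(\boldsymbol\Phi\mathbf E-\mathbf RV)\|+\|\mathbf R^\dagger\mathbf R-I\|
\le2\cdot4^{-L}+4\cdot2^{-L}\le\delta .
$$

The matrix $(V-X)/\delta$ is thus a contraction, and it is determined by $V$. Cut it into four blocks, each with at most $\lceil N/2\rceil\le N'$ rows and columns. Its block-diagonal part is a direct sum of two contractions. So is its off-diagonal part, up to a fixed relabelling of the outputs.

By rules (d), (a) and (b), a second arm of width $8M'$ and depth $D'+4$ realizes $\lambda$ times the average of these two parts, namely $\lambda(V-X)/(2\delta)$. Combining the arms with rule (b) gives

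$$
\frac{1}{1+2\delta}\,\lambda X+\frac{2\delta}{1+2\delta}\,\frac{\lambda(V-X)}{2\delta}=\frac{\lambda V}{1+2\delta}.
$$

The width is at most $(Q+8)M'+4K^2QM_0+2N\le6K^2QM'$. The depth is at most $D'+18hD_0+2\lceil\log N\rceil+2$. Equation (2) gives $D_0\ge\log\mu$, so $\lceil\log N\rceil+1\le b+D_0+1\le hD_0$. The depth bound follows. ∎

### Step 6: Iteration

*Proof of the Proposition.* Start from $N=Kd$ and repeat $N\mapsto N-\lfloor N/17\rfloor$ until $N\le\mu$. Each step multiplies $N$ by at most $33/34$. Since $(33/34)^{24}<1/2$, there are at most $24b$ steps.

At the last size, the given layout realizes all unitaries with $\lambda=1$. Applying Lemma 3 back along the sequence, we realize $\lambda\,\mathrm U(Kd)$ with a factor $\lambda$ that is independent of the target and satisfies

$$
\lambda\ge(1+2\delta)^{-24b}\ge e^{-48b\delta}\ge e^{-240/512}>\tfrac12 .
$$

Attenuate to $\lambda=1/2$ and apply rule (c). The result is exactly universal. Its depth is at most $3(D_0+480\,bhD_0+1)$, and its width is at most $2(6K^2Q)^{24b}M_0$. Both have the stated form, because $h=O(b\log b)$. ∎

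*Proof of Theorem 1.* Start from the square design on 32 modes and apply the Proposition $\lceil n/b\rceil$ times. The result is universal on at least $m$ modes, and hence on $m$ modes. Since $\lceil n/b\rceil\le2n/b$, the bounds (3) follow.

For the last assertion take $b=\lceil c'\varepsilon^{-1}\log(1/\varepsilon)\rceil$, where the absolute constant $c'$ is large enough that $\log(cb^2\log b)\le\varepsilon b$. Then $D\le2^{\varepsilon(n+b)}$ and $b\log b=O(\varepsilon^{-1}\log^2(1/\varepsilon))$. The finitely many sizes with $n<b$ are covered by the square design. ∎

## Supplementary Note 3: Details on the crossbar design

The decomposition below is a block form of the Schur parametrization of contractions [17]. The scalar couplers of a Haar-random mesh are known to concentrate near a fixed state [18], and we need a block analogue of this fact.

Changing only the constants in Eq. (4), we may assume that $m$ is large, that $m=qs$ for an integer $q$, and that $s\le c_1\sqrt m$ for a small absolute constant $c_1$. We write $\|\cdot\|_2$ for the Frobenius norm.

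*Weak crossings –* All $2s\times2s$ unitaries $V$ with $\|V-I\|_2\le1$ are realized with width $O(s^2)$ and depth $O(\log2s)$.

To see this, let $\rho_i$ be the norm of row $i$ of $V-I$, so that $\sum_i\rho_i^2\le1$. Split input $j$ into waveguides $(i,j)$ with amplitudes $\rho_i$, sending any remainder to an extra waveguide. For each $i$, merge the waveguides $(i,j)$ with the unit row vector $(V-I)_{ij}/\rho_i$, or with any unit vector if $\rho_i=0$. This realizes $V-I$. Averaging with $I$ gives $V/2$, and rule (c) gives $V$. The auxiliary waveguides end up empty and can be reused.

*The array –* Let $U\in\mathrm U(m)$ and $X=U/2$. Define the $2m\times m$ isometries

$$
e=\begin{pmatrix}I\\0\end{pmatrix},\qquad f=\begin{pmatrix}X^\dagger\\ \frac{\sqrt3}{2}I\end{pmatrix}.
$$

Then $f^\dagger e=X$, and the Gram matrix of all $2m$ columns is at least $I/2$.

Split the columns into blocks $e_1,\dots,e_q$ and $f_1,\dots,f_q$ of size $s$. Let $S_{i,j}$ be the span of $f_1,\dots,f_i,e_1,\dots,e_j$. With $\ominus$ denoting the orthogonal complement, define the $s$-dimensional spaces

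$$
A_{i,j}=S_{i,j}\ominus S_{i,j-1},\qquad C_{i,j}=S_{i,j}\ominus S_{i-1,j}.
$$

For $1\le i,j\le q$ they satisfy

$$
A_{i-1,j}\oplus C_{i,j}=S_{i,j}\ominus S_{i-1,j-1}=A_{i,j}\oplus C_{i,j-1}.
$$

Give each of these spaces an orthonormal basis, and let $V^{ij}$ be the change of coordinates from the left decomposition to the right one. Use $e_j$ as the basis of $A_{0,j}$ and $f_i$ as that of $C_{i,0}$. Choose the other bases successively by polar decomposition, so that both diagonal blocks of every $V^{ij}$ are positive semidefinite.

Regard $V^{ij}$ as the crossing of input bundle $j$ with output bundle $i$. It receives its inputs from crossings $(i-1,j)$ and $(i,j+1)$. The array thus has $2q-1$ stages, ordered by $i-j$, with at most $q$ crossings in each.

At every point of the array, the amplitudes are the coordinates of one fixed vector of $\mathbb C^{2m}$. The vector $ex$ has coordinates $x$ in the spaces $A_{0,j}$, zero in the spaces $C_{i,q}$, and $Xx$ in the spaces $C_{i,0}$. Hence the array realizes $X$.

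*Strength of a crossing –* Let $\Pi$ project on $S_{i-1,j-1}^\perp$. The spaces $A_{i-1,j}$ and $C_{i,j-1}$ are spanned by $\Pi e_j$ and $\Pi f_i$. The Gram matrices of these two families are Schur complements of matrices that are at least $I/2$, so they are also at least $I/2$. The block $\Omega$ of $V^{ij}$ connecting the two spaces therefore obeys

$$\|\Omega\|_2\le2\|Y_{ij}\|_2,\qquad Y_{ij}=f_i^\dagger\Pi e_j .$$

By unitarity, the other off-diagonal block has the same Frobenius norm. Each diagonal block $P$ satisfies $0\le P\le I$, so $\|I-P\|_2^2\le\mathrm{Tr}(I-P^2)=\|\Omega\|_2^2$. Thus

$$
\|V^{ij}-I\|_2\le4\|Y_{ij}\|_2 .
\tag{S6}
$$

Let $X_0=X_{<i,<j}$ consist of the first $i-1$ block rows and $j-1$ block columns of $X$. Inverting the Gram matrix of the vectors spanning $S_{i-1,j-1}$ gives

$$
Y_{ij}=X_{ij}+X_{i,<j}\,X_0^\dagger(I-X_0X_0^\dagger)^{-1}X_{<i,j}.
\tag{S7}
$$

*Random targets –* Expanding (S7) gives one product of $k$ factors for each odd $k$. Every factor is a submatrix of $U/2$ or of its adjoint. Hence $Y_{ij}$ is a Lipschitz function of $U$ in Frobenius norm, with constant at most $\sum_kk2^{-k}=2$. Reversing the sign of block row $i$ of $U$ reverses the sign of $Y_{ij}$, so its Haar mean is zero.

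We use concentration on the unitary group [19, Corollary 17]. There is an absolute constant $c_0>0$ such that every real function $\varphi$ on $\mathrm U(m)$ that is $\Lambda$-Lipschitz in Frobenius norm satisfies, under the Haar measure,

$$\Pr(|\varphi-\mathbb E\varphi|\ge t)\le2e^{-c_0mt^2/\Lambda^2}.$$

Applied to the real and imaginary parts of each entry, this gives $\mathbb E\|Y_{ij}\|_2^2=O(s^2/m)$. For $c_1$ small enough, $\mathbb E\|Y_{ij}\|_2\le1/8$. Applied to $\|Y_{ij}\|_2$ itself, it then gives

$$
\Pr\Big(\max_{i,j}\|Y_{ij}\|_2>\tfrac14\Big)\le2m^2e^{-c_0m/256}<\tfrac12
$$

for large $m$.

By (S6), all crossings are weak for a set $\mathcal G$ of unitaries of measure greater than $1/2$. Building the array from weak crossings and applying rule (c), we realize $\mathcal G$ with width $O(qs^2)$ and depth $O(q\log2s)$.

*All targets –* We use the randomization noted in Ref. [9]. For fixed $U$ and Haar-random $U'$, both $U'$ and $UU'^\dagger$ are Haar distributed. With positive probability both lie in $\mathcal G$. Two copies of the layout in series then realize $U=(UU'^\dagger)U'$, which proves Theorem 2. ∎

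## Supplementary Note 4: Details on the noise bounds

*Fidelity –* Write $\tau=\tau_0+\xi$, with $\tau_0=2^{-1/2}$ and $|\xi|\le1-\tau_0$. Since $(\tau_0-\xi)^2-(1-\tau^2)=2\xi^2$,

$$
0\le\tau_0-\xi-\sqrt{1-\tau^2}\le\frac{2\xi^2}{\sqrt2-1}\le5\xi^2 .
$$

As $\mathbb E\xi=0$, it follows that $\|\mathbb EB(\tau)-B(\tau_0)\|\le5\sigma_{BS}^2$. The mean of each phase matrix in Eq. (1) is within $1-e^{-\sigma_{PS}^2/2}\le\sigma_{PS}^2/2$ of its ideal value.

The four factors are independent and their means are contractions, so the mean of a cell is within $\kappa$ of the ideal cell. A layer is a direct sum of cells, and the same bound holds for it at any width. By independence of the layers, the full transfer matrices satisfy

$$
\|\mathbb E\tilde W-W\|\le\kappa D .
\tag{S8}
$$

Hence $\mathrm{Re}\,\mathbb E\,\mathrm{Tr}(U^\dagger\tilde U)/m\ge1-\kappa D$. The inequality $|z|^2\ge2\,\mathrm{Re}\,z-1$ gives Eq. (5).

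*Many photons –* Write $W^\dagger\tilde W=e^{iH}$ with $H$ Hermitian and $\|H\|\le\pi$. For $|\theta|\le\pi$ we have $|\theta|\le\frac\pi2|e^{i\theta}-1|$. Together with (S8), this gives for each unit vector $v$

$$
\mathbb E\|Hv\|^2\le\frac{\pi^2}4\Big(2-2\,\mathrm{Re}\,v^\dagger W^\dagger(\mathbb E\tilde W)v\Big)\le\frac{\pi^2}2\kappa D .
$$

The overlap of the ideal and noisy output states is the expectation of $e^{i\hat H}$ in the input Fock state, where $\hat H=\sum_{jk}H_{jk}a_j^\dagger a_k$. The terms with $j\ne k$ produce mutually orthogonal Fock states. Since the occupation numbers $n_j$ are at most one,

$$
\mathrm{Var}\,\hat H=\sum_{j\ne k}|H_{jk}|^2n_k(n_j+1)\le2\sum_{k:\,n_k=1}\sum_j|H_{jk}|^2 .
$$

Thus $\mathbb E\,\mathrm{Var}\,\hat H\le\pi^2p\kappa D$.

Apply $1-\cos x\le x^2/2$ to the difference of two independent measurement outcomes of $\hat H$. This gives $1-|\langle e^{i\hat H}\rangle|^2\le\mathrm{Var}\,\hat H$. The total variation distance is at most the trace distance $(1-|\langle e^{i\hat H}\rangle|^2)^{1/2}$, and Jensen's inequality yields Eq. (6).

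*Losses –* Each layer is multiplied by the scalar $10^{-\eta/20}$, which cancels in $\mathcal F$. This completes the proof of Theorem 3. ∎

*Layouts without auxiliary modes –* An angular error $x$ in one element multiplies $U$ by $e^{ixG}$, where $G$ is unitarily equivalent to the generator of that element. To second order it lowers $\mathcal F$ by

$$x^2\left[\mathrm{Tr}\,G^2/m-(\mathrm{Tr}\,G/m)^2\right].$$

At this order, the mean contributions of independent errors add.

For the beam splitters and for $\omega$, we have $\mathrm{Tr}\,G=0$ and $\mathrm{Tr}\,G^2=2$. For $\phi$, both traces equal one. The beam splitter angle $\arccos\tau$ has variance $2\sigma_{BS}^2$ to leading order. Summing the four contributions of each cell gives Eq. (7).

## References

[1] F. Flamini, N. Spagnolo, N. Viggianiello, A. Crespi, R. Osellame and F. Sciarrino, *Benchmarking integrated photonic architectures*, arXiv:1705.09211 (2017).

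[2] M. Reck, A. Zeilinger, H. J. Bernstein and P. Bertani, Phys. Rev. Lett. **73**, 58 (1994).

[3] W. R. Clements, P. C. Humphreys, B. J. Metcalf, W. S. Kolthammer and I. A. Walmsley, Optica **3**, 1460 (2016).

[4] R. Barak and Y. Ben-Aryeh, J. Opt. Soc. Am. B **24**, 231 (2007).

[5] S. Bandyopadhyay, R. Hamerly and D. Englund, Optica **8**, 1247 (2021).

[6] R. Hamerly, S. Bandyopadhyay and D. Englund, *Asymptotically fault-tolerant programmable photonics*, arXiv:2109.05367.

[7] S. Aaronson and A. Arkhipov, *The computational complexity of linear optics*, arXiv:1011.3245, Sec. 6.3.

[8] S. Pai *et al.*, *Scalable and self-correcting photonic computation using balanced photonic binary tree cascades*, arXiv:2210.16935.

[9] G. Rosenthal, *Query and depth upper bounds for quantum unitaries via Grover search*, Quantum **10**, 2144 (2026).

[10] OpenAI, *Polynomial-time unitary synthesis from a Boolean oracle*, preprint, github.com/openai/math (5 October 2026).

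[11] D. W. Berry, A. S. Rawat, S. Simon and G. H. Low, *Linear-query unitary synthesis with a classically computable Boolean oracle*, arXiv:2612.20543 (2026).

[12] B. Nehoran, J. Slote and H. Yuen, *All unitaries have constant depth quantum circuits*, arXiv:2609.40351 (2026).

[13] P. Yuan, W. Zi and S. Zhang, *Exact unitary synthesis: simultaneously optimal in size and depth-ancilla tradeoff*, arXiv:2610.07010 (2026).

[14] D. W. Berry, A. M. Childs, R. Cleve, R. Kothari and R. D. Somma, Phys. Rev. Lett. **114**, 090502 (2015).

[15] V. E. Beneš, Bell Syst. Tech. J. **43**, 1641 (1964).

[16] J. Batson, D. A. Spielman and N. Srivastava, SIAM J. Comput. **41**, 1704 (2012).

[17] T. Constantinescu, *Schur Parameters, Factorization and Dilation Problems* (Birkhäuser, 1996).

[18] R. Burgwal *et al.*, arXiv:1704.01945 (2017); N. J. Russell, L. Chakhmakhchyan, J. L. O'Brien and A. Laing, New J. Phys. **19**, 033007 (2017).

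[19] E. S. Meckes and M. W. Meckes, *Spectral measures of powers of random matrices*, Electron. Commun. Probab. **18**, no. 78 (2013).
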